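\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{hypothesis}[proposition]{Hypothesis}
\numberwithin{equation}{section}

\newcommand{\Zd}{{\mathbb Z^d}}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\X}{\mathcal X}
\newcommand{\DD}{\mathbf D}
\newcommand{\LL}{\mathsf L}
\newcommand{\Lip}{\mathscr L}
\newcommand{\ep}{\varepsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}

\title[Long-range correlations without detailed balance]{Long-range correlations of conservative dynamics without detailed balance: anisotropic zero-range processes}
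\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the zero-range process on $\Zd$, $d\ge2$, with jump rates that depend on the lattice direction and are close to those of independent walks. We prove that it has a unique ergodic stationary measure at every density. Under this measure, the covariance of two local functions at separation $z$ is an explicit quadrupole kernel of order $|z|^{-d}$, up to an error $O(|z|^{-d-\delta})$. The kernel vanishes at all densities if and only if detailed balance holds. This confirms for this model a prediction of Garrido, Lebowitz, Maes and Spohn (1990), which Maes and Redig (1991) supported by a formal expansion. We also obtain the sharp relaxation rate and the hydrodynamic limit. The proof carries the regularization--homogenization scheme of Gu and Yang to a setting where the stationary measure is unknown, by means of a second-class particle.
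\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The range of correlations is a basic feature of a stationary state. For a Gibbs measure at high temperature, correlations decay exponentially. Garrido, Lebowitz, Maes and Spohn \cite{GLMS}, and Grinstein, Lee and Sachdev \cite{GLS}, predicted a different picture for dynamics that have a conservation law and violate detailed balance. For a translation invariant anisotropic dynamics on $\Zd$ with $d\ge2$, one should generically have
\begin{equation}\label{eq.prediction}
|\cov[\eta_0,\eta_z]|\asymp|z|^{-d}
\end{equation}
in most directions, however weak the interaction is. This is known as \emph{generic scale invariance}. It had been observed numerically in driven lattice gases \cite{ZWLV}.

The prediction rests on a solvable example. If $W_1,\dots,W_d$ are independent space-time white noises, the equation
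\[
\partial_tY=\sum_{i=1}^d\DD_i\,\partial_i^2Y+\sum_{i=1}^d\sqrt{2\Phi_i}\,\partial_iW_i
\]
has a stationary solution with spectral density $\sum_i\Phi_ik_i^2/\sum_i\DD_ik_i^2$. Under detailed balance, the Einstein relation makes $\Phi_i/\DD_i$ independent of $i$, and the solution is a white noise. Otherwise the spectral density is discontinuous at $k=0$, and \eqref{eq.prediction} follows.

Passing from this example to a particle system meets two obstacles. The stationary measure is not explicit, and the equations for its correlation functions do not close. Long-range correlations can be computed in special models where the equations do close, such as the boundary driven exclusion process \cite{Spohn}. For attractive systems, coupling arguments classify the ergodic stationary measures. However, they only show that the possible densities form a closed set, and they give no decay of correlations; see \cite{BGRS,GS}.

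The closest work to ours is that of Maes and Redig \cite{MR} on the anisotropic zero-range process; see also the phenomenological argument of van Beijeren \cite{vB}. They expanded the correlations around the system of independent walks and proved that the series converges for small times. Letting $t\to\infty$ term by term, they found a quadrupole decay of order $|z|^{-d}$. This last step is formal. To our knowledge it has not been justified, and \eqref{eq.prediction} has not been proved for a particle system whose correlation equations do not close.

Much more is known about the decay in time for reversible systems. After the works of Bertini and Zegarlinski \cite{BZ} and of Janvresse, Landim, Quastel and Yau \cite{JLQY}, Gu and Yang \cite{GY} identified the leading term of $\var[P_tu]$ for non-gradient exclusion processes; see \cite{GYZ,GZ} for further results on that model. Their key observation is that a homogenization estimate with an arbitrarily small rate, applied to a spatially averaged observable, turns a nearly optimal bound into an exact asymptotic formula. Their proof takes place in the $L^2$ space of an explicit reversible measure. We show that the idea survives without such a measure, and we use it to prove \eqref{eq.prediction} in the regime considered by Maes and Redig.

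\subsection{Main results}
Let $d\ge2$ and $\N=\{0,1,\dots\}$. A configuration is $\eta\in\N^{\Zd}$, and $\delta_x$ is the configuration with a single particle, at $x$. Translations act by $(\tau_z\eta)_x=\eta_{x+z}$ and $\tau_zF=F\circ\tau_z$. The \emph{anisotropic zero-range process} has generator
\[
\mathcal LF(\eta):=\sum_{x\in\Zd}\sum_{|e|=1}g_e(\eta_x)\big(F(\eta-\delta_x+\delta_{x+e})-F(\eta)\big),\qquad g_{\pm e_i}:=g_i,
\]
and $P_t$ denotes its semigroup. We work under the following condition.

\begin{hypothesis}\label{hyp}
For $1\le i\le d$ we have $g_i(0)=0$, and the increments $a_i(n):=g_i(n+1)-g_i(n)$ satisfy
\[
|a_i(n)-1|\le\ep\qquad\text{for all }n\in\N.
\]
Here $\ep\le\ep_0$, where $\ep_0>0$ is a small constant depending only on $d$.
\end{hypothesis}

If the $g_i$ are proportional to one another, the process is reversible with respect to product measures. Otherwise detailed balance fails, as one sees by moving one particle of an isolated pile around a unit square in both directions.

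A \emph{local function} means a Lipschitz function of finitely many coordinates. The word \emph{ergodic} refers to translations and includes translation invariance.

\begin{theorem}\label{thm.stat}
For every $\rho\ge0$ there is a unique ergodic stationary measure $\mu_\rho$ with $\mu_\rho(\eta_0)=\rho$. For every ergodic law $\mu'$ of density $\rho$ and every local function $u$, we have $\mu'(P_tu)\to\mu_\rho(u)$ as $t\to\infty$. The function $\tilde u(\rho):=\mu_\rho(u)$ is of class $C^1$.
\end{theorem}

For $\rho>0$ we define
\[
\Phi_i:=\mu_\rho(g_i(\eta_0)),\qquad \DD_i:=\Phi_i'(\rho),\qquad \DD:=\operatorname{diag}(\DD_i),\qquad \chi_i:=\frac{\Phi_i}{\DD_i}.
\]
We will see that $|\DD_i-1|\le\ep$. Let $\omega_d$ be the area of the unit sphere of $\R^d$. The \emph{quadrupole kernel} is
\begin{equation}\label{eq.defK}
\K_\rho(z):=\frac{1}{\omega_d\sqrt{\det\DD}\;|y|^d}\sum_{i=1}^d\chi_i\Big(1-d\,\frac{y_i^2}{|y|^2}\Big),\qquad y:=\DD^{-1/2}z .
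\end{equation}
It vanishes identically if and only if $\chi_1=\dots=\chi_d$. Our main theorem is the following.

\begin{theorem}\label{thm.main}
There is $\delta(d)>0$ such that, for every $\rho>0$ and all local functions $u,v$,
\begin{equation}\label{eq.main}
\cov_{\mu_\rho}[u,\tau_zv]=\tilde u'(\rho)\,\tilde v'(\rho)\,\K_\rho(z)+O(|z|^{-d-\delta})\qquad\text{as }|z|\to\infty .
\end{equation}
Moreover, with $\bar\chi:=\frac1d\sum_i\chi_i$,
\begin{equation}\label{eq.relax}
\var_{\mu_\rho}[P_tu]=\frac{\tilde u'(\rho)^2\,\bar\chi}{\sqrt{(8\pi t)^d\det\DD}}+O(t^{-\frac d2-\delta})\qquad\text{as }t\to\infty .
\end{equation}
\end{theorem}

Whenever $\K_\rho\not\equiv0$, the covariances $\cov[\eta_0,\eta_z]$ are therefore not absolutely summable. The next statement says when this happens.

\begin{theorem}\label{thm.generic}
\begin{enumerate}
\item If the $g_i$ are proportional, then $\K_\rho\equiv0$ for all $\rho$. Otherwise, the set $\{\rho>0:\K_\rho\not\equiv0\}$ is open and has $0$ in its closure.
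\item Let $g_i(n)=n+\ep h_i(n)$, where the $h_i$ are fixed $1$-Lipschitz functions vanishing at $0$ and $h_1-h_2$ is not linear. Then for every $\rho>0$ outside a discrete set, $\K_\rho\not\equiv0$ for all sufficiently small $\ep>0$.
\end{enumerate}
\end{theorem}

The same estimates give the hydrodynamic limit.

\begin{theorem}\label{thm.hydro}
Let $0\le\rho_0\in L^1\cap L^\infty(\R^d)$. Let the initial occupation numbers be independent Poisson variables, the mean at $x$ being the average of $\rho_0$ on $N^{-1}(x+[0,1)^d)$. Then for all $t>0$ and $\varphi\in C_c^\infty(\R^d)$,
\[
N^{-d}\sum_x\varphi(x/N)\,\eta_{tN^2}(x)\xrightarrow[N\to\infty]{L^2}\int_{\R^d}\varphi\,\rho(t,\cdot),
\]
where $\rho$ is the unique weak solution in $L^2_{\rm loc}([0,\infty);L^2(\R^d))$ of $\partial_t\rho=\sum_i\partial_i^2\Phi_i(\rho)$ with initial datum $\rho_0$.
\end{theorem}

These results are perturbative, and they use that the model is attractive and of gradient type. The prediction remains open for strong interactions, and for the two-temperature and driven Kawasaki dynamics.

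\subsection{Sketch of the proof}
Write $D_xF(\xi):=F(\xi+\delta_x)-F(\xi)$. The central objects are the response function of $u$ and its mean,
\begin{equation}\label{eq.defU}
U_t(x,\xi):=D_xP_tu(\xi),\qquad \bar U_t(x):=\mu_\rho\big(U_t(x,\cdot)\big).
\end{equation}
Every stationary covariance is a time integral of products of spatial gradients of response functions; see \eqref{eq.cov}. Theorem~\ref{thm.main} thus follows once $U_t$ is close to $\tilde u'\Psi_t$, where $\Psi_t$ is the Gaussian density with covariance $2t\DD$. Set $V_t:=\bar U_t-\tilde u'\Psi_t$ and let $\phi_\ell$ be a mollifier at a scale $\ell$ slightly smaller than $\sqrt t$. Following \cite{GY}, we decompose
\[
\boxed{\;U_t-\tilde u'\Psi_t=\underbrace{(U_t-\bar U_t)}_{\text{higher order}}+\underbrace{\phi_\ell*V_t}_{\text{homogenization}}+\underbrace{(V_t-\phi_\ell*V_t)}_{\text{regularization}}.\;}
\]

\subsubsection{Higher-order terms}
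In \cite{BZ,GY}, the function $\bar U_t$ is the coefficient of the first Wiener chaos, and the other chaoses decay faster. We have no orthogonal expansion. Instead we use that an added particle is a \emph{balanced} random walk in the environment formed by the others. Its kernel obeys the usual bounds on two derivatives, in every environment, up to a factor $t^\kappa$ with $\kappa$ small. This is a lattice version of the perturbative theory of Cordes \cite{Cordes}. It lets us construct $\mu_\rho$ together with a concentration inequality, and then bound $U_t-\bar U_t$ through the second derivatives $D_{x'}D_xP_tu$.

Representing covariances by a walk in a dynamic environment goes back to Naddaf and Spencer \cite{NS} for gradient fields. Calder\'on--Zygmund estimates at small contrast were used there by Conlon and Spencer \cite{CS}. Combining a variance inequality with sensitivity bounds is the method of Gloria and Otto \cite{GO}. See also \cite{CDS} for non-reversible equations with additive noise.

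\subsubsection{Homogenization}
Since $U_t$ is concentrated, $\bar U_t$ nearly satisfies the Chapman--Kolmogorov equation. This identifies its low Fourier modes with a small polynomial rate. As for other balanced walks \cite{Lawler}, no first-order corrector appears.

\subsubsection{Regularization}
Convolving $\bar U_t$ with $\phi_\ell$ amounts to averaging $u$ over translations, which is the regularization of \cite{JLQY}. Its cost is controlled by the gradient bound. As in \cite{GY}, the homogenization rate does not depend on $\kappa$, so it absorbs every factor $t^\kappa$ lost along the way.

\subsection{Organization of the paper}
Section~\ref{sec.pre} introduces the second-class particle. The stationary measures are constructed in Section~\ref{sec.stat}, and the decomposition above is carried out in Section~\ref{sec.homo}. Theorems~\ref{thm.main} and~\ref{thm.generic} are proved in Section~\ref{sec.cov}, and Theorem~\ref{thm.hydro} in Section~\ref{sec.hydro}. Appendix~\ref{sec.app} contains the proof of the heat kernel bounds.

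\section{Preliminaries}\label{sec.pre}

\subsection{Notations}
\subsubsection{Constants}
We fix
\[
\sigma:=\frac1{30(d+1)},\qquad \kappa:=\frac{\sigma}{100}.
\]
The constant $\ep_0\le1/(2d)$ is the one given by Lemma~\ref{lem.kernel}. Constants $C$ may depend on $d$, on an upper bound for the densities involved, and on the support and Lipschitz constant of the local functions $u,v$. They do not depend on the rates.

\subsubsection{Functions on the lattice}
We write $\nabla_ef(x)=f(x+e)-f(x)$, $\Delta_i=\nabla_{e_i}+\nabla_{-e_i}$ and $\Delta=\sum_i\Delta_i$. We let $|\nabla^jf(x)|$ be the largest modulus of a $j$-fold difference at $x$, and $\|\cdot\|_q$ the norm of $\ell^q(\Zd)$. For every integer $\ell\ge1$,
\begin{equation}\label{eq.interp}
|\nabla_ef(x)|\le\ell^{-1}|f(x+\ell e)-f(x)|+\ell\max_{0\le j<\ell}|\nabla^2f(x+je)| .
\end{equation}
Set $\br t:=1+t$ and
\[
\G_t(x):=\br t^{-\frac d2}\big(1+|x|^2/\br t\big)^{-d-1}.
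\]
This function varies by a bounded factor over distances of order $\sqrt{\br t}$. For $q\ge1$ and $0\le j\le3$ it satisfies
\begin{equation}\label{eq.G}
\|\G_t\|_q\le C\br t^{-\frac d2(1-\frac1q)},\qquad \G_s*\G_t\le C\G_{s+t},\qquad\sum_x|x|^j\G_t(x)\le C\br t^{\frac j2}.
\end{equation}

\subsubsection{Functions of the configuration}
Let $\alpha(x):=(1+|x|)^{-d-1}$. The state space is $\X:=\{\eta:\sum_x\alpha(x)\eta_x<\infty\}$, which carries every law with bounded mean occupation numbers. Let $\Lip$ be the set of $F:\X\to\R$ that are Lipschitz for the distance $\sum_x\alpha(x)|\eta_x-\eta_x'|$. For such $F$ we set
\[
\LL F(x):=\sup_\xi|D_xF(\xi)| .
\]
In expressions such as $\nabla_eD_xF(\xi)$, the difference acts on $x$ while the configuration $\xi$ stays frozen.

For a bounded function $\lambda\ge0$ on $\Zd$, let $\nu_\lambda$ be the product Poisson measure with means $\lambda(x)$. If $\lambda_\theta$ is affine in $\theta$ and $F\in\Lip$, then
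\begin{equation}\label{eq.Poisson}
\frac{\mathrm d}{\mathrm d\theta}\nu_{\lambda_\theta}(F)=\sum_x\dot\lambda_\theta(x)\,\nu_{\lambda_\theta}(D_xF).
\end{equation}

\subsection{Heat kernel of a balanced walk}
Let $a_i(t,x)\in[1-\ep,1+\ep]$ be measurable. Denote by $p(s,x;t,y)$ the transition kernel of the walk that jumps from $x$ to each of $x\pm e_i$ at rate $a_i(t,x)$.

\begin{lemma}\label{lem.kernel}
There exist $\ep_0>0$ and $C<\infty$, depending only on $d$, such that for $\ep\le\ep_0$ and $j=0,1,2$,
\begin{equation}\label{eq.kernel}
|\nabla_x^jp(s,x;t,y)|\le C\br{t-s}^{\kappa-\frac j2}\,\G_{t-s}(x-y).
\end{equation}
Moreover, $p(0,x;T,0)\ge T^{-C}$ whenever $T\in\{4,4^2,\dots\}$ and $|x|\le\sqrt T$.
\end{lemma}

The proof is deterministic and is given in Appendix~\ref{sec.app}.

\subsection{The second-class particle}
To each site $x$, direction $e=\pm e_i$ and level $k\ge1$, attach an independent Poisson clock of rate $a_i(k-1)$. When it rings and $\eta_x\ge k$, one particle jumps from $x$ to $x+e$. This constructs the process from all finite configurations at once, and it preserves their order.

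If $\xi_t$ starts from $\xi$, then the process started from $\xi+\delta_x$ has the form $\xi_t+\delta_{Z_t}$. The \emph{second-class particle} $Z_t$ jumps to each of $Z_t\pm e_i$ at rate $a_i(\xi_t(Z_t))$. It never jumps simultaneously with $\xi_t$, and it has no influence on $\xi_t$. Given the trajectory $(\xi_t)$, it is therefore the walk of Lemma~\ref{lem.kernel} with coefficients $a_i(\xi_t(x))$. Writing $p^\xi$ for its kernel, we obtain
\begin{equation}\label{eq.rep}
D_xP_tF(\xi)=\E_\xi\Big[\sum_yp^\xi(0,x;t,y)\,D_yF(\xi_t)\Big].
\end{equation}
By \eqref{eq.kernel}, for $j=0,1,2$,
\begin{equation}\label{eq.apriori}
\sup_\xi|\nabla^jD_xP_tF(\xi)|\le C\br t^{\kappa-\frac j2}(\G_t*\LL F)(x).
\end{equation}
A jump from $x$ to $x+e$ changes $F(\eta)$ by $\nabla_eD_xF(\eta-\delta_x)$. Hence, with
\[
\Gamma(F,F')(\eta):=\sum_{x,e}g_e(\eta_x)\,\nabla_eD_xF(\eta-\delta_x)\,\nabla_eD_xF'(\eta-\delta_x),
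\]
we have the usual identity
\begin{equation}\label{eq.Gamma}
P_t(FF')-P_tF\,P_tF'=\int_0^tP_{t-s}\Gamma(P_sF,P_sF')\dd s .
\end{equation}

As in \cite{Liggett,Andjel}, the process started from $\eta\in\X$ is the increasing limit of the processes started from finite truncations of $\eta$. By \eqref{eq.apriori} it stays in $\X$, and $P_t\Lip\subset\Lip$. The formulas \eqref{eq.rep}--\eqref{eq.Gamma} extend to $\X$ and $\Lip$ by dominated convergence. For \eqref{eq.Gamma}, one first treats $F=F'=\sum_x\alpha(x)\eta_x$ by monotone convergence, which provides the dominating function. Finally, $\mathcal L\eta_x=\sum_i\Delta_ig_i(\eta_\cdot)(x)$, so a translation invariant law keeps its density.

\section{Stationary measures}\label{sec.stat}
This section proves the following statement, and the uniqueness part of Theorem~\ref{thm.stat}.

\begin{proposition}\label{prop.stat}
For every $\rho\ge0$ there is an ergodic stationary measure $\mu_\rho$ of density $\rho$ such that, for all $F\in\Lip$, $p\ge2$ and $t\ge0$,
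\begin{align}
\|F-\mu_\rho(F)\|_{L^p(\mu_\rho)}&\le C_p\|\LL F\|_{3/2},\label{eq.conc}\\
|\nu_\rho(P_tF)-\mu_\rho(F)|&\le C\br t^{\kappa-\frac15}\|\LL F\|_1 .\label{eq.rate}
\end{align}
\end{proposition}

We need a concentration inequality that is uniform in time, and a comparison between initial conditions.

\begin{lemma}\label{lem.conc}
Let $\eta_0\sim\nu_\lambda$ with $\lambda\le K$. Then $\E[\eta_t(x)]\le K$, and for all $F\in\Lip$, $p\ge2$ and $t\ge0$,
\[
\|F(\eta_t)-\E[F(\eta_t)]\|_{L^p}\le C(p,K,d)\,\|\LL F\|_{3/2}.
\]
\end{lemma}

\begin{proof}
The first claim follows by comparison with $\nu_K$. For the second, Fatou's lemma allows us to assume that $\lambda$ has finite support. By Young's inequality and \eqref{eq.G},
\begin{equation}\label{eq.Young}
\|\G_s*\LL F\|_2\le\|\G_s\|_{6/5}\|\LL F\|_{3/2}\le C\br s^{-\frac d{12}}\|\LL F\|_{3/2}.
\end{equation}

\textit{Step~1: the initial condition.} Reveal the variables $\eta_0(x)$ one at a time. The martingale increments of $P_tF(\eta_0)$ are bounded by $(\eta_0(x)+K)\,\LL(P_tF)(x)$. The inequalities of Burkholder and Minkowski bound its centered $L^p$ norm by $C_p\|\LL(P_tF)\|_2$. This is at most $C_p\|\LL F\|_{3/2}$, by \eqref{eq.apriori} and \eqref{eq.Young}.

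\textit{Step~2: the dynamics.} Consider the martingale $M_s:=P_{t-s}F(\eta_s)-P_tF(\eta_0)$. By \eqref{eq.apriori} and $g_e(n)\le2n$, its predictable quadratic variation at time $t$ is at most
\[
\int_0^t\sum_x\eta_{t-s}(x)\,c_s(x)\dd s,\qquad c_s(x):=C\br s^{2\kappa-1}(\G_s*\LL F)(x)^2 .
\]
By \eqref{eq.Young}, $\int_0^\infty\sum_xc_s(x)\dd s\le C\|\LL F\|_{3/2}^2$, and the jumps of $M$ are at most $C\|\LL F\|_{3/2}$. The Burkholder--Rosenthal inequality \cite{Burk} bounds $\|M_t\|_{L^p}$ by $C_p$ times the sum of the $L^p$ norms of the largest jump and of the square root of the predictable variation. With $A_q:=\sup_{s,x,\lambda}\|\eta_s(x)\|_{L^q}$, we get
\[
\|F(\eta_t)-\E[F(\eta_t)]\|_{L^p}\le C_p(1+A_{p/2})^{\frac12}\|\LL F\|_{3/2}.
\]
The choice $F(\eta)=\eta_x$ gives $A_p\le K+C_p(1+A_{p/2})^{1/2}$. Since $A_1\le K$, every $A_p$ is finite.
\end{proof}

\begin{lemma}\label{lem.compare}
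Partition $\Zd$ into cubes $B$ of side $\ell\le\sqrt{\br t}$, and pick $x_B\in B$. Write $\eta(B)=\sum_{x\in B}\eta_x$. For $F\in\Lip$ and $\eta,\eta'\in\X$,
\[
|P_tF(\eta)-P_tF(\eta')|\le C\br t^\kappa\sum_B(\G_t*\LL F)(x_B)\Big(|\eta(B)-\eta'(B)|+\frac{\ell\,\eta(B)}{\sqrt{\br t}}\Big).
\]
Moreover, $\sum_B\ell^d(\G_t*\LL F)(x_B)\le C\|\LL F\|_1$.
\end{lemma}

\begin{proof}
We turn $\eta$ into $\eta'$ one cube at a time. In $B$, move $\min(\eta(B),\eta'(B))$ particles by at most $d\ell$ steps each, and add or delete the remaining ones. Apply \eqref{eq.apriori} with $j=1$ to each step, and with $j=0$ to each addition or deletion. Both claims follow, since $\G_t*\LL F$ varies by a bounded factor on each cube.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.stat} and of uniqueness]
\textit{Step~1: existence.} Take $\eta\sim\nu_\rho P_s$ and $\eta'\sim\nu_\rho$. Lemma~\ref{lem.conc} gives $\E|\eta(B)-\eta'(B)|\le C\ell^{2d/3}\le C\ell^{d-2/3}$. Lemma~\ref{lem.compare} with $\ell=\lfloor\br t^{3/10}\rfloor$ then yields
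\[
|\nu_\rho(P_{s+t}F)-\nu_\rho(P_tF)|\le C\br t^{\kappa-\frac15}\|\LL F\|_1\qquad\text{for all }s\ge0 .
\]
The laws $\nu_\rho P_t$ are tight, so they converge to a translation invariant law $\mu_\rho$. Second moments are uniformly bounded, and each $F\in\Lip$ is approximated in $L^1$ by local functions, uniformly in $t$. The convergence thus holds for all $F\in\Lip$. It follows that $\mu_\rho$ has density $\rho$, is stationary, and satisfies \eqref{eq.rate}. Lemma~\ref{lem.conc} passes to the limit and gives \eqref{eq.conc}. Applied to spatial averages of bounded local functions, \eqref{eq.conc} shows that $\mu_\rho$ is ergodic.

\textit{Step~2: uniqueness.} Let $\eta\sim\mu'$ and $\eta'\sim\mu_\rho$ be independent, where $\mu'$ is ergodic with density $\rho$. Fix $\ell$, and shift the partition by an independent uniform vector. Obtain $\eta''$ from $\eta$ by adding or deleting $|\eta(B)-\eta'(B)|$ particles in each cube, according to a fixed rule, so that $\eta''(B)=\eta'(B)$. The pair $(\eta,\eta'')$ is translation invariant. By the ergodic theorem,
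\[
\gamma_\ell:=\E|\eta(0)-\eta''(0)|\longrightarrow0\qquad\text{as }\ell\to\infty .
\]
With the same clocks, both processes stay between those started from $\eta\wedge\eta''$ and $\eta\vee\eta''$, whose densities differ by $\gamma_\ell$. Hence $|\E[P_tu(\eta)]-\E[P_tu(\eta'')]|\le C\gamma_\ell$. On the other hand, Lemma~\ref{lem.compare} gives $|\E[P_tu(\eta'')]-\mu_\rho(u)|\le C\ell\,t^{\kappa-1/2}$. Let $t\to\infty$ and then $\ell\to\infty$. This proves $\mu'(P_tu)\to\mu_\rho(u)$, and uniqueness follows.
\end{proof}

\section{Homogenization of the response function}\label{sec.homo}
Throughout this section $u$ is a local function, and $U_t,\bar U_t$ are as in \eqref{eq.defU}. By \eqref{eq.apriori},
\begin{equation}\label{eq.Ubound}
\sup_\xi|\nabla^jU_t(x,\xi)|\le C\br t^{\kappa-\frac j2}\G_t(x),\qquad j=0,1,2 .
\end{equation}
Let $\Psi_t(x):=\prod_i(4\pi t\DD_i)^{-1/2}e^{-x_i^2/(4t\DD_i)}$. The aim of the section is to replace the bound for $j=1$ by an asymptotic formula.

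\begin{proposition}\label{prop.homo}
For all $t\ge1$, $x\in\Zd$ and $|e|=1$,
\[
\mu_\rho\Big(g_e(\eta_x)\,\big|\nabla_eU_t(x,\eta-\delta_x)-\tilde u'(\rho)\,\partial_e\Psi_t(x)\big|\Big)\le Ct^{-\frac{d+1}2-\frac\sigma2+\kappa}.
\]
\end{proposition}

\subsection{Faster decay of the higher-order terms}

\begin{lemma}\label{lem.second}
For all $t\ge0$ and $x\in\Zd$,
\[
\|\LL\, U_t(x,\cdot)\|_{3/2}\le C\br t^{4\kappa-\frac13}\G_t(x),\qquad\|\LL\, U_t(x,\cdot)\|_1\le C\br t^{4\kappa}\G_t(x).
\]
In particular, by \eqref{eq.conc},
\begin{equation}\label{eq.fluct}
\|U_t(x,\cdot)-\bar U_t(x)\|_{L^2(\mu_\rho)}\le C\br t^{4\kappa-\frac13}\G_t(x).
\end{equation}
\end{lemma}

\begin{proof}
By continuity it suffices to bound $D_{x'}U_t(x,\xi)$ for finite $\xi$. Let $\xi_s'=\xi_s+\delta_{Z_s'}$ start from $\xi+\delta_{x'}$, and put
\[
w(s,y):=\sum_{y'}p^\xi(s,y;t,y')\,D_{y'}u(\xi_t).
\]
Define $w'$ in the same way from $\xi'$. By \eqref{eq.rep}, $D_{x'}U_t(x,\xi)=\E[w'(0,x)-w(0,x)]$.

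The function $w$ solves $\partial_sw+\sum_ia_i(\xi_s(y))\Delta_iw=0$. The coefficients of the equation for $w'$ differ from these only at $y=Z_s'$, and by at most $2\ep$. Duhamel's formula gives
\begin{multline*}
|w'(0,x)-w(0,x)|\le\sum_yp^{\xi'}(0,x;t,y)\,|D_yu(\xi_t')-D_yu(\xi_t)|\\
+C\int_0^tp^{\xi'}(0,x;s,Z_s')\,|\nabla^2w(s,Z_s')|\dd s .
\end{multline*}
A term of the first sum vanishes unless both $y$ and $Z_t'$ lie in the support of $u$. We bound $p^{\xi'}$ and $\nabla^2w$ by \eqref{eq.kernel}, which holds in every environment. We then take the expectation, using \eqref{eq.kernel} once more for the law of $Z_s'$. This yields
\begin{multline*}
|D_{x'}U_t(x,\xi)|\le C\br t^{3\kappa}\G_t(x)\G_t(x')\\
+C\br t^{3\kappa}\int_0^t\frac1{\br{t-s}}\sum_y\G_s(x-y)\,\G_s(x'-y)\,\G_{t-s}(y)\dd s .
\end{multline*}
The right side does not depend on $\xi$. By Minkowski's inequality and \eqref{eq.G}, its $\ell^q$ norm in $x'$ is at most
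\[
C\br t^{3\kappa}\G_t(x)\Big(\|\G_t\|_q+\int_0^t\frac{\|\G_s\|_q}{\br{t-s}}\dd s\Big).
\]
Since $d\ge2$, we have $\|\G_s\|_{3/2}\le C\br s^{-1/3}$. The bracket is thus at most $C\br t^{-1/3}\log(2+t)$ for $q=3/2$, and at most $C\log(2+t)$ for $q=1$.
\end{proof}

Applying \eqref{eq.rep} to $F=P_tu$ gives
\begin{equation}\label{eq.CKexact}
U_{s+t}(x,\xi)=\E_\xi\Big[\sum_yp^\xi(0,x;s,y)\,U_t(y,\xi_s)\Big].
\end{equation}
Let $K_s$ be the law of $Z_s$ when $Z_0=0$ and $\xi_0\sim\mu_\rho$. We average \eqref{eq.CKexact} over $\mu_\rho$ and replace $U_t(y,\xi_s)$ by $\bar U_t(y)$. By \eqref{eq.kernel} and \eqref{eq.fluct}, we obtain the approximate Chapman--Kolmogorov equation
\begin{equation}\label{eq.CK}
\sum_x\Big|\bar U_{s+t}(x)-\sum_yK_s(y)\,\bar U_t(x+y)\Big|\le C\br s^\kappa\br t^{4\kappa-\frac13}.
\end{equation}

\subsection{Identification of the constants}
The next lemma plays the role of the perturbation formula in \cite{GY}. It completes the proof of Theorem~\ref{thm.stat}.

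\begin{lemma}\label{lem.mass}
The function $\tilde u$ is $C^1$. On bounded intervals, $\tilde u'$ has a modulus of continuity that does not depend on the rates. The total mass $m_t:=\sum_x\bar U_t(x)$ satisfies
\begin{equation}\label{eq.mass}
|m_t-\tilde u'(\rho)|\le C\br t^{5\kappa-\frac13}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq.CK}, $|m_{s+t}-m_t|\le C\br t^{5\kappa-1/3}$ for $s\le\br t$. Summing over dyadic times, we find that $m_t$ converges to a limit $m(\rho)$ at the rate \eqref{eq.mass}.

By \eqref{eq.Poisson},
\[
m_t^\nu(\rho):=\frac{\mathrm d}{\mathrm d\rho}\nu_\rho(P_tu)=\sum_x\nu_\rho(U_t(x,\cdot)).
\]
Let $\xi_0\sim\nu_\rho$. Lemma~\ref{lem.conc}, Lemma~\ref{lem.second} and \eqref{eq.rate} give
\[
\E|U_t(y,\xi_t)-\bar U_t(y)|\le C\br t^{5\kappa-\frac15}\G_t(y).
\]
Translation invariance implies $\sum_x\E[p^\xi(0,x;t,y)]=1$. Hence \eqref{eq.CKexact} with $s=t$ shows that $|m_{2t}^\nu-m_t|\le C\br t^{6\kappa-1/5}$. So $m_t^\nu\to m$, uniformly on bounded intervals and uniformly in the rates.

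By \eqref{eq.Poisson} and Lemma~\ref{lem.second}, $m_t^\nu$ is Lipschitz in $\rho$ with constant $C\br t^{4\kappa}$. This gives the modulus of continuity of $m$. Since $\nu_\rho(P_tu)\to\tilde u(\rho)$, we conclude that $\tilde u'=m$.
\end{proof}

For $u=g_i(\eta_0)$, translation invariance turns $m_t$ into $\E[a_i(\xi_t(Z_t))]$, where $Z_0=0$ and $\xi_0\sim\mu_\rho$. Therefore $|\DD_i-1|\le\ep$, and
\begin{equation}\label{eq.D}
\E[a_i(\xi_t(Z_t))]=\DD_i+O(\br t^{5\kappa-\frac13}).
\end{equation}

\subsection{Homogenization of the low modes}
We write $\hat f(k):=\sum_xf(x)e^{-ik\cdot x}$, and $\hat U_t$ for the transform of $\bar U_t$.

\begin{lemma}\label{lem.low}
For $t\ge1$ and $|k|\le t^{\sigma-1/2}$,
\[
\big|\hat U_t(k)-\tilde u'(\rho)\,e^{-tk\cdot\DD k}\big|\le Ct^{5\kappa-\frac1{15}}.
\]
\end{lemma}

\begin{proof}
Let $n:=\lceil t^{1/5}\rceil$, $\tau:=t/n$ and $\varphi(k):=\sum_yK_\tau(y)e^{ik\cdot y}$. Since $|\varphi|\le1$, iterating \eqref{eq.CK} gives
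\[
|\hat U_t(k)-\varphi(k)^{n-1}\hat U_\tau(k)|\le Cn\tau^{5\kappa-\frac13}\le Ct^{5\kappa-\frac1{15}}.
\]
By \eqref{eq.Ubound} and \eqref{eq.mass},
\[
|\hat U_\tau(k)-\tilde u'(\rho)|\le C\big(|k|\tau^{\frac12+\kappa}+\tau^{5\kappa-\frac13}\big)\le Ct^{\kappa+\sigma-\frac1{10}}.
\]

It remains to compute $\varphi^{n-1}$. The process $Z$ is a martingale that jumps along the axes. Its covariance matrix at time $\tau$ is thus diagonal, with entries $2\int_0^\tau\E[a_i(\xi_s(Z_s))]\dd s$. Also $\E|Z_\tau|^3\le C\tau^{3/2+\kappa}$, by \eqref{eq.kernel}. Since $\tau|k|^2\le1$, Taylor's formula and \eqref{eq.D} give
\[
|\varphi(k)-e^{-\tau k\cdot\DD k}|\le C\big(|k|^2\tau^{\frac23+5\kappa}+|k|^3\tau^{\frac32+\kappa}\big).
\]
Both terms on the left have modulus at most one, so
\[
|\varphi(k)^{n-1}-e^{-tk\cdot\DD k}|\le Ct^{5\kappa}\big(t^{2\sigma-\frac4{15}}+t^{3\sigma-\frac1{10}}\big)+C\tau|k|^2 .
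\]
As $\sigma\le1/90$, all these errors are at most $Ct^{5\kappa-1/15}$.
\end{proof}

\subsection{Regularization}

\begin{proof}[Proof of Proposition~\ref{prop.homo}]
\textit{Step~1: the mean.} Let $V_t:=\bar U_t-\tilde u'(\rho)\Psi_t$ on $\Zd$. Choose a Schwartz function $\phi$ of integral one whose Fourier transform is supported in the unit ball. Put $\phi_\ell(x):=\ell^{-d}\phi(x/\ell)$, with $\ell:=t^{1/2-\sigma}$. By Poisson summation, $\sum_x\phi_\ell(x)=1$, the function $\hat\phi_\ell$ is bounded and supported in $\{|k|\le1/\ell\}$, and $\hat\Psi_t(k)=e^{-tk\cdot\DD k}+O(e^{-ct})$ on this set. Lemma~\ref{lem.low} and \eqref{eq.Ubound} give, respectively,
\begin{align*}
\|\phi_\ell*V_t\|_\infty&\le C\ell^{-d}\,t^{5\kappa-\frac1{15}},\\
\|V_t-\phi_\ell*V_t\|_\infty&\le C\ell\,\|\nabla V_t\|_\infty\le C\ell\,t^{\kappa-\frac{d+1}2}.
\end{align*}
Since $d\sigma\le1/30$, we deduce that $\|V_t\|_\infty\le Ct^{-d/2-\sigma+\kappa}$.

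\textit{Step~2: the fluctuation.} By Lemma~\ref{lem.second}, removing one particle changes $U_t(y,\cdot)$ by at most $Ct^{4\kappa-1/3-d/2}$. Also, $g_e(\eta_x)$ is bounded in $L^2(\mu_\rho)$. Together with \eqref{eq.fluct} and Step~1, this gives, for all $x$ and $y$,
\[
\mu_\rho\Big(g_e(\eta_x)\,\big|U_t(y,\eta-\delta_x)-\tilde u'(\rho)\Psi_t(y)\big|\Big)\le Ct^{-\frac d2-\sigma+\kappa}.
\]

\textit{Step~3: the gradient.} Apply \eqref{eq.interp} to $f=U_t(\cdot,\eta-\delta_x)-\tilde u'(\rho)\Psi_t$, with the integer $\lceil t^{(1-\sigma)/2}\rceil$ in place of $\ell$. The first term is controlled by Step~2. The second is controlled by $\|\nabla^2f\|_\infty\le Ct^{\kappa-1-d/2}$, which follows from \eqref{eq.Ubound}. Each contributes at most $Ct^{-(d+1)/2-\sigma/2+\kappa}$. Finally, $\nabla_e\Psi_t=\partial_e\Psi_t+O(t^{-1-d/2})$.
\end{proof}

\section{Long-range correlations}\label{sec.cov}

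\subsection{The quadrupole kernel}
For $F\in\Lip$, the bounds \eqref{eq.conc} and \eqref{eq.apriori} give $\var_{\mu_\rho}[P_tF]\le C\br t^{2\kappa-d/3}\|\LL F\|_1^2$, which tends to zero. Integrating \eqref{eq.Gamma} against $\mu_\rho$ and letting $t\to\infty$, we get
\begin{equation}\label{eq.cov}
\cov_{\mu_\rho}[F,F']=\int_0^\infty\mu_\rho\big(\Gamma(P_sF,P_sF')\big)\dd s .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Define
\[
I_t(z):=\mu_\rho\big(\Gamma(P_tu,P_t\tau_zv)\big),\qquad J_t(z):=-2\tilde u'\tilde v'\sum_i\Phi_i\,\partial_i^2\Psi_{2t}(z).
\]

\textit{Step~1: the integrand.} The sum defining $I_t(z)$ contains two gradients. By \eqref{eq.Ubound}, they are bounded by $C\br t^{\kappa-1/2}\G_t(x)$ and $C\br t^{\kappa-1/2}\G_t(x-z)$. Hence
\begin{equation}\label{eq.Ismall}
|I_t(z)|\le C\br t^{2\kappa-1}\G_t(z).
\end{equation}
For $t\ge1$, we replace the two gradients one after the other, using Proposition~\ref{prop.homo} and translation invariance. In each replacement the other factor has a deterministic bound whose sum over $x$ is at most $Ct^{\kappa-1/2}$. This gives
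\[
I_t(z)=2\tilde u'\tilde v'\sum_i\Phi_i\sum_x\partial_i\Psi_t(x)\,\partial_i\Psi_t(x-z)+O\big(t^{-\frac d2-1-\frac\sigma2+2\kappa}\big).
\]
The sum over $x$ is a Riemann sum, equal to $-\partial_i^2\Psi_{2t}(z)+O(t^{-(d+3)/2})$. Therefore, uniformly in $z$,
\begin{equation}\label{eq.Ilarge}
|I_t(z)-J_t(z)|\le Ct^{-\frac d2-1-\frac\sigma3}\qquad\text{for }t\ge1 .
\end{equation}

\textit{Step~2: decay in space.} Let $T:=|z|^{2-\sigma/(2d)}$. For $|z|\ge1$, the function $J_t(z)$ also satisfies \eqref{eq.Ismall}. Using \eqref{eq.Ismall} on $[0,T]$ and \eqref{eq.Ilarge} on $[T,\infty)$, we find
\[
\int_0^\infty|I_t(z)-J_t(z)|\dd t\le CT^{\frac d2+1+2\kappa}|z|^{-2d-2}+CT^{-\frac d2-\frac\sigma3}\le C|z|^{-d-\frac\sigma5}.
\]
Let $q_t$ be the heat kernel of the Laplacian on $\R^d$, so that $\Psi_t(z)=(\det\DD)^{-1/2}q_t(y)$ with $y=\DD^{-1/2}z$. The Green function of the Laplacian has gradient $-y/(\omega_d|y|^d)$, whence
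\[
\int_0^\infty\partial_i^2q_t(y)\dd t=\frac1{\omega_d|y|^d}\Big(d\,\frac{y_i^2}{|y|^2}-1\Big).
\]
Thus $\int_0^\infty J_t(z)\dd t=\tilde u'\tilde v'\K_\rho(z)$. With \eqref{eq.cov}, this proves \eqref{eq.main} for $\delta=\sigma/5$.

\textit{Step~3: decay in time.} Take $v=u$ and $z=0$. By \eqref{eq.cov}, $\var_{\mu_\rho}[P_tu]=\int_t^\infty I_s(0)\dd s$. Moreover,
\[
J_s(0)=\frac{(\tilde u')^2\sum_i\chi_i}{2s\sqrt{(8\pi s)^d\det\DD}}.
\]
Integrating \eqref{eq.Ilarge} over $[t,\infty)$ proves \eqref{eq.relax}.
\end{proof}

\subsection{Non-vanishing of the kernel}
The equality $\chi_i=\chi_j$ means that $(\Phi_i/\Phi_j)'=0$. To rule it out, we show that the one-site marginals of $\mu_\rho$ distinguish the rate functions.

\begin{lemma}\label{lem.complete}
Let $h:\N\to\R$ be Lipschitz, with $h(0)=0$ and $h\not\equiv0$. Then $\mu_\rho(h(\eta_0))\ne0$ for all sufficiently small $\rho>0$.
\end{lemma}

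\begin{proof}
Let $n\ge1$ be the first point where $h$ does not vanish. We normalize $h(n)=1$ and choose $A$ with $|h(k)|\le Ak$. Let $T$ be the power of $4$ in $[\rho^{-4},4\rho^{-4})$. Write $\pi_k(\eta):=\P_\eta[\eta_T(0)\ge k]$ and
\[
Y(\eta):=C_0\br T^\kappa\sum_x\G_T(x)\,\eta_x,
\]
where $C_0$ is the constant in \eqref{eq.kernel}.

\textit{Step~1: adding the particles one by one.} Enumerate the particles of $\eta$ as $x_1,x_2,\dots$, and let $\eta^j_t$ start from the first $j$ of them. Then $\eta^j_t=\eta_t^{j-1}+\delta_{Z_t^j}$, where $Z^j$ is a second-class particle in the environment $\eta^{j-1}$. If $\eta_T(0)\ge k+1$, there is some $j$ with $\eta_T^{j-1}(0)=k$ and $Z_T^j=0$. Conditioning on $\eta^{j-1}$ and using \eqref{eq.kernel}, we obtain
\[
\pi_{k+1}\le Y\pi_k\qquad\text{for all }k\ge0 .
\]
Consequently there is $y_0=y_0(n,A)>0$ such that, on $\{Y\le y_0\}$,
\[
\E_\eta[h(\eta_T(0))]\ge\pi_n-\sum_{j\ge1}\big(1+A(n+j)\big)\pi_{n+j}\ge\tfrac12\pi_n .
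\]
In all cases, $|\E_\eta[h(\eta_T(0))]|\le A\,\E_\eta[\eta_T(0)]\le AY$. Finally, suppose that $\eta$ has at least $n$ particles in the ball $\{|x|\le\sqrt T\}$. Listing these first and using the lower bound of Lemma~\ref{lem.kernel} $n$ times, we get $\pi_n\ge T^{-Cn}$.

\textit{Step~2: averaging over $\mu_\rho$.} The mean of $Y$ is at most $CT^{\kappa-1/4}$, and $\|\LL Y\|_{3/2}\le CT^{\kappa-1/3}$. By \eqref{eq.conc}, $\|Y\|_{L^p}\le C_pT^{-1/5}$ for every $p$. Hence both $\mu_\rho(Y>y_0)$ and $\mu_\rho(Y\mathbf 1_{\{Y>y_0\}})$ decay faster than every power of $T$.

The number of particles in the ball has mean of order $T^{d/2-1/4}$. By \eqref{eq.conc}, its standard deviation is at most $CT^{d/3}$, which is of smaller order since $d\ge2$. This number thus exceeds $n$ with probability tending to one. By stationarity, for small $\rho$,
\[
\mu_\rho(h(\eta_0))\ge\tfrac14T^{-Cn}-A\,\mu_\rho(Y\mathbf 1_{\{Y>y_0\}})>0 .\qedhere
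\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.generic}]
(1) If the $g_i$ are proportional, so are the $\Phi_i$, and the $\chi_i$ coincide. Suppose now that $g_i$ and $g_j$ are not proportional. The set in the statement is open because the $\chi_i$ are continuous. If $\chi_i=\chi_j$ on some interval $(0,r)$, then $\Phi_i=c\,\Phi_j$ there for a constant $c$. This contradicts Lemma~\ref{lem.complete} for $h=g_i-cg_j$.

(2) Let $h:=h_1-h_2$, $H_\ep(\rho):=\mu_\rho(h(\eta_0))$ and $H(\rho):=\nu_\rho(h(\eta_0))$. Since $\Phi_i=\rho+\ep\mu_\rho(h_i(\eta_0))$, we have
\[
\Phi_1'\Phi_2-\Phi_2'\Phi_1=\ep\big(\rho H_\ep'-H_\ep\big)+O(\ep^2).
\]
Let $\mathcal L_0$ be the generator of independent walks, for which $\nu_\rho$ is stationary. For $u=h(\eta_0)$, the bound \eqref{eq.Ubound} and $|g_e(n)-n|\le\ep n$ give
\[
|\nu_\rho(P_tu)-\nu_\rho(u)|=\Big|\int_0^t\nu_\rho\big((\mathcal L-\mathcal L_0)P_su\big)\dd s\Big|\le C\ep t .
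\]
With \eqref{eq.rate}, this shows that $H_\ep\to H$ pointwise as $\ep\to0$. The derivatives $H_\ep'$ are equicontinuous by Lemma~\ref{lem.mass}, so $H_\ep'\to H'$ as well.

The function $\rho H'-H$ is entire. It vanishes identically only if $H$ is linear, that is, only if $h$ is linear. Its zeros thus form a discrete set. Outside this set, $\chi_1\ne\chi_2$ for small $\ep>0$.
\end{proof}

\section{Hydrodynamic limit}\label{sec.hydro}
The main point is a quantitative form of local equilibrium.

\begin{proposition}\label{prop.LE}
Let $\eta_0\sim\nu_\lambda$ with $\lambda\le K$, and put $r_t(x):=\E[\eta_t(x)]$. For every local function $u$, uniformly in $x$ and $\lambda$,
\[
\big|\E[\tau_xu(\eta_t)]-\tilde u(r_t(x))\big|\le C\br t^{-\frac1{11}}.
\]
\end{proposition}

\begin{proof}
The function $r_t(\cdot+e)$ is the mean profile for the initial intensity $\lambda(\cdot+e)$. Let $\lambda_\theta$ interpolate linearly between $\lambda$ and this intensity, and let $F(\eta)=\eta_x$. By \eqref{eq.Poisson} and summation by parts,
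\[
\nabla_er_t(x)=\int_0^1\sum_y\lambda(y)\,\nu_{\lambda_\theta}\big(\nabla_{-e}D_yP_tF\big)\dd\theta .
\]
Hence $\|\nabla r_t\|_\infty\le C\br t^{\kappa-1/2}$, by \eqref{eq.apriori}.

We may assume that $x=0$ and $t\ge4$. Let $\tau:=\sqrt t$, $\ell:=\lfloor\tau^{3/10}\rfloor$, $r:=r_{t-\tau}(0)$ and $\eta'\sim\mu_r$. By Lemma~\ref{lem.conc} and \eqref{eq.conc},
\[
\ell^{-d}\,\E|\eta_{t-\tau}(B)-\eta'(B)|\le C\ell^{-\frac23}+C(|x_B|+\ell)\,t^{\kappa-\frac12}.
\]
Lemma~\ref{lem.compare}, applied with time $\tau$, gives
\[
|\E[u(\eta_t)]-\tilde u(r)|\le C\tau^\kappa\big(\tau^{-\frac15}+\tau^{\frac12}t^{\kappa-\frac12}\big)\le Ct^{-\frac1{11}}.
\]
The case $u(\eta)=\eta_0$ shows that $|r_t(0)-r|\le Ct^{-1/11}$. We conclude because $\tilde u$ is Lipschitz on $[0,K]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.hydro}]
By Lemma~\ref{lem.conc}, the variance of the empirical average is $O(N^{-2d/3})$. It remains to identify its mean.

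Let $\rho^N(t,y):=r_{tN^2}(\lfloor Ny\rfloor)$. Let $\Delta_i^N$ be $N^2$ times the second difference of step $1/N$ in direction $i$, and $\Delta^N:=\sum_i\Delta_i^N$. The function $H_i(\rho):=\Phi_i(\rho)-\rho$, extended by zero to $\rho<0$, is $\ep$-Lipschitz. We have
\begin{equation}\label{eq.discrete}
\partial_t\rho^N=\sum_i\Delta_i^N\big(\rho^N+H_i(\rho^N)+R_i^N\big),
\end{equation}
where $|R_i^N|\le2\ep\rho^N$ and, by Proposition~\ref{prop.LE}, $|R_i^N|\le C\br{tN^2}^{-1/11}$. Since $\int\rho^N(t,\cdot)=\int\rho_0$, it follows that $R^N\to0$ in $L^2:=L^2([0,T]\times\R^d)$.

For $f=(f_1,\dots,f_d)$ define
\[
\mathcal S_Nf(t):=\sum_i\int_0^te^{(t-s)\Delta^N}\Delta_i^Nf_i(s)\dd s ,
\]
and define $\mathcal S$ likewise with the derivatives $\partial_i^2$. The symbols of the operators $-\Delta_i^N$ are nonnegative and add up to the symbol of $-\Delta^N$. Plancherel's identity in space and Young's inequality in time thus give
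\[
\|\mathcal S_Nf\|^2_{L^2}\le\sum_i\|f_i\|_{L^2}^2 .
\]
The same bound holds for $\mathcal S$, and $\mathcal S_N\to\mathcal S$ strongly by dominated convergence.

A function $\rho\in L^2$ is a weak solution if and only if $\rho=q_t*\rho_0+\mathcal S(H(\rho))$. This equation has a unique solution, because $\ep\sqrt d<1$. Comparing it with the Duhamel form of \eqref{eq.discrete}, we obtain
\[
\|\rho^N-\rho\|_{L^2}\le\ep\sqrt d\,\|\rho^N-\rho\|_{L^2}+o(1).
\]
So $\rho^N\to\rho$ in $L^2$. Testing \eqref{eq.discrete} against $\varphi$ gives $\int\varphi\,\rho^N(t,\cdot)\to\int\varphi\,\rho(t,\cdot)$ for each $t$.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem.kernel}}\label{sec.app}
After reversing time and translating, \eqref{eq.kernel} becomes a statement about the bounded solution of
\[
\partial_tw=\sum_ia_i(t,x)\Delta_iw,\qquad w(0,\cdot)=\mathbf 1_{\{0\}} .
\]
We use the parabolic Calder\'on--Zygmund inequality on the lattice. For $2\le p<\infty$ and every compactly supported Lipschitz map $f:\R\to\ell^p(\Zd)$,
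\begin{equation}\label{eq.CZ}
\|\nabla^2f\|_{L^p(\R\times\Zd)}\le C(p,d)\,\|(\partial_t-\Delta)f\|_{L^p(\R\times\Zd)}.
\end{equation}
Indeed, the bound for $\Delta f$ is Lamberton's maximal regularity theorem for symmetric Markov semigroups \cite{Lamberton}. The passage to $\nabla^2f$ uses the boundedness on $\ell^p(\Zd)$ of the discrete Riesz transforms $\nabla_e(-\Delta)^{-1/2}$ \cite{LP}. Set $\theta:=\kappa/3$.

\smallskip
\textit{Step~1: a barrier.} Let $m\ge(d+1)/\theta$, $\beta:=d/2-\theta$ and $T:=t+t_0$. Consider
\[
b(t,x):=T^{-\beta}(1+y)^{-m},\qquad y:=\frac{|x|^2}{4(m+1)(1+\ep)T}.
\]
Put $s:=y/(1+y)$ and $\beta_0:=\frac d2\cdot\frac m{m+1}\cdot\frac{1-\ep}{1+\ep}$. Direct differentiation gives
\[
\partial_tb=\frac bT(ms-\beta),\qquad\sum_ia_i\,\partial_i^2b\le\frac bT\big(ms(1-s)-\beta_0(1-s)\big).
\]
Therefore
\[
\partial_tb-\sum_ia_i\,\partial_i^2b\ge\frac bT\big(\beta_0-\beta-\beta_0s+ms^2\big)\ge\frac bT\Big(\beta_0-\beta-\frac{\beta_0^2}{4m}\Big).
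\]
For $m$ large and $\ep$ small, the last bracket is at least $\theta/2$. Since $|\Delta_ib-\partial_i^2b|\le C_mT^{-2}b$, the function $b$ is a supersolution of the lattice equation when $t_0$ is large. The comparison principle gives
\begin{equation}\label{eq.barrier}
0\le w(t,x)\le C\br t^{\theta-\frac d2}\big(1+|x|^2/\br t\big)^{-m}.
\end{equation}
This proves \eqref{eq.kernel} for $j=0$, and for all $j$ when $t\le2$.

\smallskip
\textit{Step~2: second differences.} Let $t\ge2$ and $p:=(d+2)/(2\theta)$. Choose a cutoff $\zeta$ in time that is supported in $[t/4,2t]$, equals $1$ on $[t/2,t]$, and satisfies $|\zeta'|\le C/t$. Then
\[
(\partial_s-\Delta)(\zeta w)=\zeta'w+\sum_i(a_i-1)\Delta_i(\zeta w).
\]
If $\ep\,d\,C(p,d)\le1/2$, the last sum can be absorbed in \eqref{eq.CZ}. With \eqref{eq.barrier}, we obtain
\[
\|\nabla^2(\zeta w)\|_{L^p}\le C\|\zeta'w\|_{L^p}\le Ct^{2\theta-1-\frac d2}.
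\]
So $\|\nabla^2w(s)\|_\infty\le Ct^{2\theta-1-d/2}$ for some $s\in[t-1,t]$. The equation gives $\|\partial_s\nabla^2w\|_\infty\le C\|\nabla^2w\|_\infty$, so the same bound holds at time $t$.

Up to a constant, $|\nabla^2w(t,x)|$ is also bounded by the right side of \eqref{eq.barrier}. The geometric mean of the two bounds, with weights $1-\theta$ and $\theta$, proves \eqref{eq.kernel} for $j=2$. The case $j=1$ follows from \eqref{eq.interp} with $\ell=\lceil\sqrt t\,\rceil$.

\smallskip
\textit{Step~3: the lower bound.} Let $r\ge1$, and start the walk $Z$ at any time from a point $x$ with $|x|\le2r$. Couple it with a walk $S$ of rate one in each direction, so that the two jump together at the largest possible rate. Then $Z-S$ is a martingale that jumps at rate at most $2d\ep$.

After a time $3r^2$, we have $|S|\le r/2$ with probability at least $2c$, for some $c=c(d)>0$. By Chebyshev's inequality, $|Z-S|>r/2$ has probability at most $C\ep$. For small $\ep$, we thus have $|Z|\le r$ with probability at least $c$.

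Let $T=4^k$, and apply this successively with $r=2^{k-1},\dots,2,1$. It takes a total time $T-1$. During the last unit of time, the walk goes from $\{|x|\le1\}$ to $0$ with probability bounded below. Hence $p(0,x;T,0)\ge c'c^k\ge T^{-C}$. \qed

\end{document}
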